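\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ho}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\La}{\Lambda}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
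\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Typical representations for all Bernstein components of $\GL_n(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-Archimedean local field. We classify the typical representations of $\GL_n(\cO_F)$ for every Bernstein component $s$ of $\GL_n(F)$, with no hypothesis on $F$, $n$ or $s$. They all occur in the representation induced from a Bushnell--Kutzko type, except precisely when the residue field has two elements and $s$ involves two inertially inequivalent totally ramified supercuspidal representations. In that case we construct all the additional typical representations; they are indexed by binary linear codes and partitions. This completes results of Henniart, Pa\v{s}k\={u}nas and Nadimpalli.
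\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a non-Archimedean local field with ring of integers $\cO_F$ and residue field $k_F$ of cardinality $q$. Put $G_n=\GL_n(F)$ and $K_n=\GL_n(\cO_F)$. The irreducible smooth complex representations of $G_n$ are partitioned, according to their inertial support, into sets $\cA_n(s)$ indexed by the Bernstein components $s$. An irreducible smooth representation $\tau$ of $K_n$ is {\bf typical} for $s$ if every irreducible smooth representation of $G_n$ containing $\tau$ belongs to $\cA_n(s)$. Under the local Langlands correspondence $s$ corresponds to a representation of the inertia group, and typical representations are the means by which it is detected on $K_n$, for instance in the Breuil--M\'ezard conjecture (see \cite{He}, \cite{EG}).

Bushnell and Kutzko \cite{BK93}, \cite{BK99} attach to each $s$ a type $(J_s,\lambda_s)$, that is, an irreducible representation of a compact open subgroup which occurs in the members of $\cA_n(s)$ and in no other irreducible representation. If $J_s\subset K_n$, the irreducible constituents of
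\begin{equation}\label{induced}
\ind_{J_s}^{K_n}\lambda_s
\end{equation}
are typical for $s$. They were described by Schneider and Zink \cite{SZ}. The problem is to decide whether there are other typical representations, and to find them.

Henniart \cite{He} solved this problem for $n=2$, and found an additional typical representation for certain principal series components when $q=2$. Pa\v{s}k\={u}nas \cite{Pa} showed that there are no others when $s$ is supercuspidal, and Nadimpalli \cite{N1} did the same when $s$ has level zero. In \cite{N2} Nadimpalli treated the components with Levi subgroup $G_{n-1}\times G_1$ for $q>2$, the principal series components for $q>3$, and all components of $G_3$ for $q>2$; the general case is stated there as an open question. For other groups see \cite{La}, \cite{LN} and \cite{MN}. In this article we solve the problem for all $F$, $n$ and $s$.

Write $s=[M,\sigma]$ with $\sigma=\sigma_1^{\boxtimes\mu_1}\boxtimes\dots\boxtimes\sigma_h^{\boxtimes\mu_h}$, where the $\sigma_i$ are supercuspidal and pairwise inertially inequivalent. Let $P_0$ be a parabolic subgroup with Levi subgroup $M$. A supercuspidal representation is \emph{totally ramified} if it is not isomorphic to its twist by any non-trivial unramified character; characters of $G_1$ are examples. Put
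$$T(s)=\begin{cases}\{i\mid \sigma_i \text{ is totally ramified}\}&\text{if } q=2,\\ \emptyset&\text{if } q>2.\end{cases}$$

\begin{theorem}\label{thmA}
Let $s$ be any Bernstein component of $G_n$, and let $(J_s,\lambda_s)$ be a Bushnell--Kutzko type for $s$ with $J_s\subset K_n$. All typical representations for $s$ occur in \eqref{induced} if and only if $\#T(s)\leq 1$. In particular this holds for every $s$ when $q>2$. If $\#T(s)\leq1$ and $\tau$ is typical for $s$, then
$$\dim\ho_{K_n}(\tau,\ind_{J_s}^{K_n}\lambda_s)=\dim\ho_{K_n}(\tau,i_{P_0}^{G_n}\sigma).$$
\end{theorem}

The remaining components also admit a complete answer. Let $p(\mu)$ be the number of partitions of $\mu$. Let $c_a$ be the number of subspaces of $\mathbb{F}_2^{\,a}$ which contain no coordinate axis and lie in no coordinate hyperplane. Thus $c_0,\dots,c_4$ are $1,0,1,2,11$.

\begin{theorem}\label{thmB}
Let $s$ be any Bernstein component of $G_n$.
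\begin{enumerate}
\item The number of isomorphism classes of typical representations for $s$ is
$$\sum_{S\subset T(s)}c_{\#S}\prod_{i\in S}p(\mu_i-1)\prod_{i\notin S}p(\mu_i).$$
\item There is a type $(J',\lambda')$ for $s$ such that the typical representations for $s$ are exactly the irreducible constituents of the representations $\ind_{gJ'g^{-1}}^{K_n}({}^g\lambda')$, where $g\in G_n$ and $gJ'g^{-1}\subset K_n$.
\end{enumerate}
\end{theorem}

Both results follow from Theorem \ref{main}, which lists the typical representations explicitly. The earlier classifications are not used in the proof.

Our starting point is that of Pa\v{s}k\={u}nas. One restricts a type to its intersection with a maximal compact subgroup, and tries to alter either its level zero part or its simple character without changing that restriction. Latham and Nevins \cite{LN} give a version of this strategy in the Bruhat--Tits building. We turn it into a descent on lattice sequences. Perturbations of rank one of a semisimple character constrain the position of the lattice fixed by the maximal compact subgroup (Proposition \ref{stable}). An argument with Gauss sums (Lemma \ref{gauss}) then allows us to move the type one step closer to that lattice.

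\section{Preliminaries}

\subsection{Basic notation}
Put $V=F^n$, $A=\End_F(V)$ and $G=G_n$. For a finite extension $E$ of $F$ we write $\cO_E$, $\fP_E$ and $k_E$ for its ring of integers, maximal ideal and residue field. We fix a character $\psi_F$ of $F$ which is trivial on $\fP_F$ and not on $\cO_F$. For $x,y\in A$ put $[x,y]=xy-yx$. Normalised parabolic induction is denoted by $i_P^G$.

A lattice sequence of period $e=e(\La)$ is a decreasing sequence $(\La(t))_{t\in\mathbb{Z}}$ of $\cO_F$-lattices in $V$ with $\La(t+e)=\fP_F\La(t)$. Put
$$\fa_t=\fa_t(\La)=\{x\in A\mid x\La(u)\subset\La(u+t)\text{ for all }u\},$$
$U(\La)=\fa_0^\times$, and $U^r(\La)=1+\fa_r$ for $r\geq1$. The annihilator of $\fa_t$ for the pairing $\psi_F(\tr(xy))$ is $\fa_{1-t}$. For $c\in\fa_{-r}$, the formula $\psi_c(1+x)=\psi_F(\tr(cx))$ defines a character of $U^r(\La)/U^{r+1}(\La)$.

Let $E=\prod_jE_j\subset A$ be a product of field extensions of $F$, with corresponding decomposition $V=\bigoplus_jV^j$ and centraliser $B$. Put $\cO_E=\prod_j\cO_{E_j}$. We call $\La$ an \emph{$E$-sequence} if $\La=\bigoplus_j\La^j$ with $\La^j(t)\subset V^j$, and $\fP_{E_j}\La^j(t)=\La^j(t+d_j)$ for all $t$, where $d_j=e(\La)/e(E_j/F)$ is an integer.

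We use the graded objects $\gr V=\bigoplus_t\La(t)/\La(t+1)$ and $\gr A=\bigoplus_t\fa_t/\fa_{t+1}$. Subgroups of $V$ and $A$ carry the induced filtrations. For example, if $\cL$ is a lattice, then $(\gr\cL)_t$ is the image of $\cL\cap\La(t)$ in $\La(t)/\La(t+1)$. For an $E$-sequence we have $\gr E=\prod_jk_{E_j}[\varpi_j^{\pm1}]$, with $\varpi_j$ of degree $d_j$. Every graded module over $k_{E_j}[\varpi_j^{\pm1}]$ is free. Choosing bases which split the $\La^j$, we see that $\gr B=\End_{\gr E}(\gr V)$. Hence each of $\gr B$ and $\gr E$ is the commutant of the other in $\gr A$.

\subsection{Bernstein decomposition and typical representations}
Let $K(\cL)$ be the stabiliser in $G$ of a lattice $\cL$. By a \emph{pair} $(\cL,\tau)$ we mean a lattice together with an isomorphism class of irreducible smooth representations of $K(\cL)$. The $G$-orbits of pairs correspond to the irreducible smooth representations of $K_n$, so we may speak of typical pairs.

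\begin{lemma}\label{occurs}
Let $(\cL,\tau)$ be typical for $s$. Let $\nu$ be an irreducible smooth representation of a compact open subgroup $Q$ of $G$. If $\ho_{K(\cL)\cap Q}(\nu,\tau)\neq0$, then $\nu$ occurs in some $\pi\in\cA_n(s)$.
\end{lemma}

\begin{proof}
The representation $\Pi=\text{c-}\ind_{K(\cL)}^G\tau$ is finitely generated. So each non-zero summand in its Bernstein decomposition has an irreducible quotient, and this quotient contains $\tau$. Therefore all irreducible subquotients of $\Pi$ lie in $\cA_n(s)$. The restriction of $\Pi$ to $Q$ contains $\ind_{K(\cL)\cap Q}^Q\tau$, and hence $\nu$. Thus some irreducible subquotient of $\Pi$ contains $\nu$.
\end{proof}

The next two facts are needed only to deduce Theorem \ref{thmA} from the main theorem.
\begin{enumerate}
\item[(B1)] A Bushnell--Kutzko type is a $G$-cover of a type which occurs once in $\sigma$. So, for $\pi$ of finite length, $\dim\ho_{J_s}(\lambda_s,\pi)$ is the number of composition factors of the Jacquet module of $\pi$ along $P_0$ which are unramified twists of $\sigma$ (see \cite[\S7]{BK98}, \cite{BK99}).
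\item[(B2)] For a suitable Bushnell--Kutzko type with $J_s\subset K_n$, the endomorphism algebra of \eqref{induced} is a tensor product of Hecke algebras of the symmetric groups $\mathfrak{S}_{\mu_i}$. It has dimension $\prod_i\mu_i!$, and \eqref{induced} has $\prod_ip(\mu_i)$ distinct irreducible constituents. Their multiplicities in $\prod_ip(\mu_i)$ suitable irreducible tempered representations form a unitriangular matrix (see \cite[\S6]{SZ}).
\end{enumerate}

\subsection{Finite general linear groups}
Let $\sG=\prod_j\sG_j$, where $\sG_j$ is a Levi subgroup of $\GL_{m_j}(k_j)$ and $k_j$ is a finite field. The \emph{support} of an irreducible representation $\boxtimes_j\rho_j$ of $\sG$ is the family, indexed by $j$, of the cuspidal supports of the $\rho_j$. Each of these is regarded as a multiset of cuspidal representations of general linear groups over $k_j$. A representation of $\sG$ is \emph{pure} if it is non-zero and all its irreducible constituents have the same support.

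\begin{lemma}\label{gauss}
Let $\sP$ be a parabolic subgroup of $\sG$ with unipotent radical $\sU$. Let $X$ be a finite-dimensional representation of a subgroup $\sH$ of $\sP$. If $\ind_{\sH}^{\sG}X$ is pure, then $\sU\subset\sH$ and $\sU$ acts trivially on $X$.
\end{lemma}

\begin{proof}
We use the Gauss sums of Kondo \cite{Ko}, and first recall the two properties that we need. Fix non-trivial additive characters $\phi_j$ of $k_j$, and put $f(g)=\prod_j\phi_j(\tr g_j)$. The central element $z_{\sG}=\sum_gf(g)g$ of $\mathbb{C}[\sG]$ acts on an irreducible representation $\rho$ by a scalar $z(\rho)$.

Let $\sP'=\sM'\sU'$ be any parabolic subgroup. The average of $f$ over $g\sU'$ is $f(g)$ if $g\in\sP'$, and is zero otherwise. So $z_{\sG}$ and $\#\sU'\cdot z_{\sM'}$ agree on $\sU'$-fixed vectors. Hence $z(\rho)$ is a positive multiple of the product of the $z(\rho')$, where $\rho'$ runs over the support of $\rho$.

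Each $z(\rho')$ is non-zero. For the trivial character of $\GL_1(k_j)$ it equals $-1$. For any other cuspidal $\rho'$, consider the function $\Phi(a)=\sum_g\phi_j(\tr(ag))\rho'(g)$ on square matrices. It is the Fourier transform of a non-zero function, so it is non-zero. If $a$ is singular, the image of $\Phi(a)$ is fixed by $\{x\mid ax=a\}$. This subgroup is the whole group or contains the unipotent radical of a proper parabolic subgroup, so $\Phi(a)=0$. If $a$ is invertible, then $\Phi(a)=z(\rho')\rho'(a)^{-1}$. Thus $z(\rho')\neq0$.

It follows that $z_{\sG}$ has non-zero trace on every pure representation, since this trace is a sum of non-zero complex numbers with the same argument.

Now let $\xi$ be an irreducible constituent of $\ind_{\sH}^{\sP}X$. The trace of $z_{\sG}$ on the pure representation $\ind_{\sP}^{\sG}\xi$ is
$$[\sG:\sP]\sum_{g\in\sP}f(g)\tr\xi(g).$$
As $f$ is constant on the cosets of $\sU$ in $\sP$, this sum vanishes unless $\xi^{\sU}\neq0$. So $\sU$ acts trivially on every such $\xi$, and hence on $\ind_{\sH}^{\sP}X$. Both assertions follow.
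\end{proof}

\subsection{Semisimple characters}\label{semisimple}
The facts below are from \cite[\S3]{St}. That paper is aimed at classical groups in odd residual characteristic, but we use only its results for general linear groups. For these in arbitrary residual characteristic see \cite[\S7]{Dat} and \cite{Sk}.

We write $[\La,m,\beta]$ for a stratum, omitting the entry which records the valuation of $\beta$, and we count null strata as simple. Let $[\La,0,\beta]$ be semisimple. Then $E=F[\beta]=\prod_{j=1}^lE_j$ is a product of fields, $\La$ is an $E$-sequence, and the blocks $[\La^j,0,\beta_j]$ are simple. Any partial sum of the blocks is semisimple. Let $B$ be the centraliser of $E$ in $A$, and put $L=\prod_j\operatorname{Aut}_F(V^j)$. Let $P=LN$ be the block upper triangular parabolic subgroup, and $\bar N$ the opposite unipotent radical.

\begin{enumerate}
\item[(S1)] The stratum $[\La,m,\beta]$ is semisimple if and only if $m<-k_0(\beta,\La)$, where $k_0(\beta,\La)$ is a negative integer or $-\infty$. The stratum $[\La',0,\beta]$ is semisimple for every $E$-sequence $\La'$, and $k_0(\beta,\La')/e(\La')$ is independent of $\La'$. If $[\La,m,\beta]$ is semisimple, then for $x\in A$ and $t\in\mathbb{Z}$,
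\begin{equation}\label{critical}
[\beta,x]\in\fa_{t-m}\ \Longrightarrow\ x\in B+\fa_{t+1}.
\end{equation}
(This is usually stated for $t=0$ and $x\in\fa_0$. Applying it to $\beta\oplus\beta$ and the sum of $\La$ with a translate gives the case $x\in\fa_t$. Iteration gives the general case.)

\item[(S2)] There are elements $\gamma_0=\beta,\gamma_1,\gamma_2,\dots$ of $\bigoplus_j\End_F(V^j)$, zero for large index, such that $[\La,r,\gamma_r]$ is semisimple, $\gamma_r-\gamma_{r-1}\in\fa_{-r}$, and $\gamma_r=\gamma_{r-1}$ whenever $[\La,r,\gamma_{r-1}]$ is semisimple. Let $C_r$ be the centraliser of $\gamma_r$. The groups attached to the stratum are
$$H^1(\La)=1+\sum_{r\geq0}C_r\cap\fa_{\lfloor r/2\rfloor+1},\qquad
J^1(\La)=1+B\cap\fa_1+\sum_{r\geq1}C_r\cap\fa_{\lceil r/2\rceil},$$
and $J(\La)=(B\cap U(\La))J^1(\La)$. For $r\geq1$, the group $H^r=H^1(\La)\cap U^r(\La)$ is the same for $\beta$ and for $\gamma_r$. A semisimple character $\theta$ of $H^1(\La)$ restricts to $H^r$ as $\theta_r\psi_{\beta-\gamma_r}$, where $\theta_r$ is a semisimple character for $\gamma_r$.

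\item[(S3)] The character $\theta$ is normalised by $J(\La)$, and its intertwining in $G$ is $J^1(\La)B^\times J^1(\La)$. The form $\theta(xyx^{-1}y^{-1})$ on $J^1(\La)/H^1(\La)$ is non-degenerate. So there is a unique irreducible representation $\eta_\La$ of $J^1(\La)$ containing $\theta$, and its dimension is $[J^1(\La):H^1(\La)]^{1/2}$.

\item[(S4)] The group $C_r^\times$ intertwines $\theta_r$. The intertwining of $\theta_r|_{H^{r+1}}$ is $\Gamma C_r^\times\Gamma$, where $\Gamma\subset U^1(\La)$ is a group which normalises $H^r$ and satisfies $\theta_r(xyx^{-1})=\theta_r(y)$ for $x\in\Gamma$ and $y\in C_r\cap U^r(\La)$. (Conjugation by $x$ multiplies $\theta_r$ by $\psi_{x^{-1}\gamma_rx-\gamma_r}$, which is trivial on $C_r\cap U^r(\La)$; see also \cite[\S9]{SkS}.)

\item[(S5)] The groups $H^1(\La)$, $J^1(\La)$ and $J(\La)$ have Iwahori decompositions with respect to $(L,P)$. Their intersections with $L$ are the products of the corresponding groups for the blocks. The character $\theta$ is trivial on the unipotent parts, and restricts to the Levi part as a product of simple characters $\theta^j$. For each $E$-sequence $\La'$ there is a semisimple character $\theta_{\La'}$ whose blocks are the transfers of the $\theta^j$. The family $(\theta_{\La'})$ is equivariant under $B^\times$.

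\item[(S6)] Given distinct endo-classes $\Theta_1,\dots,\Theta_l$ and integers $m_j\geq 1$ with $\sum_jm_j\deg\Theta_j=n$, one can choose $\beta$ and $\theta$ so that $\theta^j$ has endo-class $\Theta_j$ and $\dim_{E_j}V^j=m_j$. This is part of the classification by endo-parameters in \cite{Sk}.
\end{enumerate}

The quotient $\sG_\La=J(\La)/J^1(\La)$ is the group of automorphisms of degree zero of the $\gr E$-module $\gr V$. It is a Levi subgroup of $\prod_j\GL_{m_j}(k_j)$, where $k_j=k_{E_j}$. Given an extension $\kappa_\La$ of $\eta_\La$ to $J(\La)$, we obtain an exact functor
$$\cF_\La(\pi)=\ho_{J^1(\La)}(\kappa_\La,\pi)$$
to representations of $\sG_\La$, the action being $x\cdot f=\pi(x)f\kappa_\La(x)^{-1}$.

When $E$ is a field we take for $\kappa_\La$ a $\beta$-extension (the trivial character if $\beta=0$), and we have two further facts.
\begin{enumerate}
\item[(T1)] Suppose that every lattice of $\La$ occurs in the $E$-sequence $\La''$. The $\beta$-extensions for $\La$ and $\La''$ correspond bijectively, in such a way that $\kappa_{\La''}$ and the restriction of $\kappa_\La$ to $(B\cap U(\La''))J^1(\La)$ induce the same representation of $(B\cap U(\La''))U^1(\La'')$. See \cite[\S5.2]{BK93} and \cite[\S2]{SS08}. In particular $\cF_{\La''}(\pi)$ is the Harish-Chandra restriction of $\cF_\La(\pi)$ to $\sG_{\La''}$.
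\item[(T2)] Suppose that $\sG_\La=\GL_m(k_E)$, and let $\Theta$ be the endo-class of $\theta$. For $a\leq m$ there are bijections $\rho\mapsto\bar\rho$, from the inertial classes of supercuspidal representations of $G_{a[E:F]}$ of endo-class $\Theta$ to the cuspidal representations of $\GL_a(k_E)$, with the following properties. Let $\pi$ be irreducible, with supercuspidal support $\{\rho_i\}$. Then $\cF_\La(\pi)\neq0$ if and only if all the $\rho_i$ have endo-class $\Theta$. In that case $\cF_\La$ takes the parabolic induction of $\boxtimes_i\rho_i$ to that of $\boxtimes_i\bar\rho_i$, so $\cF_\La(\pi)$ is pure with support $\{\bar\rho_i\}$. See \cite[\S5]{SZ} and \cite{SS16}. The number of unramified characters fixing $\rho$ is $a[k_E:k_F]$ (see \cite[\S6.2]{BK93}).
\end{enumerate}

\section{Arbitrary Bernstein components}

We fix $s=[M,\sigma]$ as in the introduction. Let $\Theta_1,\dots,\Theta_l$ be the distinct endo-classes of the $\sigma_i$. By (S6) we may choose $\beta$ and $\theta$ so that $\theta^j$ has endo-class $\Theta_j$, and the factors of $\sigma$ of endo-class $\Theta_j$ define a Bernstein component $s_j$ of $\operatorname{Aut}_F(V^j)$. Let $e$ be the least common multiple of the $e(E_j/F)$. {\bf From now on $E$-sequences have period $e$}, except for the sequence $\La''$ below.

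For an $E$-sequence $\La$, let $\kappa_L$ be a product of $\beta$-extensions for the blocks. It is a representation of $J(\La)\cap L$. Put
$$J_P(\La)=H^1(\La)(J(\La)\cap P),\qquad J_P^1(\La)=J_P(\La)\cap J^1(\La).$$
By (S3) and (S5), $\kappa_L$ extends to a representation $\kappa_P$ of $J_P(\La)$ which is trivial on $H^1(\La)\cap\bar N$ and on $J^1(\La)\cap N$. We set
$$\kappa_\La=\ind_{J_P(\La)}^{J(\La)}\kappa_P.$$
This is a multiple of $\theta_\La$ on $H^1(\La)$. The form in (S3) puts the $N$-part and the $\bar N$-part of $J^1(\La)/H^1(\La)$ in duality, so $\kappa_\La$ has the same dimension as $\eta_\La$. Hence it extends $\eta_\La$, and we use it to define $\cF_\La$.

\begin{definition}
Let $\La$ be an $E$-sequence and $Y$ a graded $\gr E$-submodule of $\gr V$. The {\bf neighbour} of $\La$ defined by $Y$ is the $E$-sequence $\La'$ such that $\La'(t)$ is the inverse image of $Y_t$ in $\La(t)$.
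\end{definition}

In this situation let $\La''$ be the $E$-sequence of period $2e$ with $\La''(2t)=\La(t)$ and $\La''(2t+1)=\La'(t)$, and put $Q=Q(\La,\La')=U^1(\La'')$. The group $Q$ contains $U^1(\La)$ and $U^1(\La')$, and it stabilises every lattice of $\La$ and of $\La'$. The group $Q\cap J(\La)=(Q\cap B)J^1(\La)$ is the inverse image in $J(\La)$ of the unipotent radical of the stabiliser of $Y$ in $\sG_\La$.

The next two results extend (T1) and (T2) to the semisimple case by standard arguments. We include proofs in order to have them for all $\La$ and all residual characteristics.

\begin{lemma}\label{neighbour}
The representations $\ind_{Q\cap J(\La)}^Q\kappa_\La$ and $\ind_{Q\cap J(\La')}^Q\kappa_{\La'}$ are irreducible and isomorphic.
\end{lemma}

\begin{proof}
By (S3), the intertwining of $\theta_\La$ in $Q$ is $Q\cap J(\La)$. So the first representation is irreducible, and likewise the second. They are induced from the representations $\kappa_P$ of $Q\cap J_P(\La)$ and $Q\cap J_P(\La')$. These two groups have Iwahori decompositions, and the representations are trivial on the unipotent parts. By (T1), their restrictions to the Levi parts induce the same representation of $Q\cap L$, namely the one induced by the product of the representations $\eta$ for the blocks of $\La''$. So some element of $Q\cap L$ intertwines the restrictions to the Levi parts. By the Iwahori decompositions it intertwines the two representations $\kappa_P$.
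\end{proof}

Fix an $\cO_E$-lattice $\cM=\bigoplus_j\cM^j$, and define an $E$-sequence by
$$\La_{\cM}(t)=\bigoplus_j\fP_{E_j}^{\lceil t/d_j\rceil}\cM^j.$$
We write $J$, $J^1$, $\kappa$, $\sG$ and $\cF$ for the objects attached to $\La_{\cM}$. Put
$$\sV=\La_{\cM}(0)/\La_{\cM}(1)=\bigoplus_j\sV_j,\qquad\text{so that}\qquad \sG=\prod_j\GL_{k_j}(\sV_j).$$
By (T2), applied to each block, $\sigma$ gives a cuspidal representation $\bar\sigma=\boxtimes_i\bar\sigma_i^{\boxtimes\mu_i}$ of a Levi subgroup of $\sG$. We denote its support by $\bar s$.

\begin{proposition}\label{functor}\leavevmode
\begin{enumerate}
\item Let $\La$ be an $E$-sequence. If $\cF_\La(\pi)\neq0$ for one $\pi\in\cA_n(s)$, then this holds for all $\pi\in\cA_n(s)$, and these representations of $\sG_\La$ are pure with a common support.
\item An irreducible representation $\pi$ of $G$ lies in $\cA_n(s)$ if and only if $\cF(\pi)$ has a constituent with support $\bar s$. Moreover $\cF(i_{P_0}^G\sigma)$ is the parabolic induction of $\bar\sigma$.
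\end{enumerate}
\end{proposition}

\begin{proof}
We first show that the projection to the Jacquet module gives an isomorphism of representations of $\sG_\La$
\begin{equation}\label{jacquet}
\cF_\La(\pi)=\ho_{J_P^1(\La)}(\kappa_P,\pi)\longrightarrow\ho_{J^1(\La)\cap L}(\kappa_L,\pi_N).
\end{equation}
The method is that of \cite{Bl} and \cite{Dat}. We may assume $l>1$.

For $i<l$, consider the neighbour $\La'$ with $\La'^j(t)=\La^j(t)$ for $j\leq i$ and $\La'^j(t)=\La^j(t+1)$ for $j>i$. Its blocks are translates of those of $\La$, so we may use the same $\kappa_L$. By (S1) we may also use the same elements $\gamma_r$. The formulas in (S2) then give
$$J^1(\La')\cap N\supset J^1(\La)\cap N,\qquad H^1(\La')\cap\bar N\subset H^1(\La)\cap\bar N.$$
In this case the two representations of Lemma \ref{neighbour} are induced from $J_P^1(\La)$ and $J_P^1(\La')$. The identity map of $\kappa_L$ defines a non-zero intertwining operator between them, supported on the trivial double coset, and this operator is an isomorphism by irreducibility. By Frobenius reciprocity, averaging over $J_P^1(\La')$ is therefore a bijection
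$$\ho_{J_P^1(\La)}(\kappa_P,\pi)\longrightarrow\ho_{J_P^1(\La')}(\kappa_P,\pi).$$
By the inclusions above, it is simply averaging over $J^1(\La')\cap N$.

Repeat this with $i$ running cyclically through $1,\dots,l-1$. We obtain sequences $\La_a$ such that $J^1(\La_a)\cap N$ increases to $N$ and $H^1(\La_a)\cap\bar N$ decreases to $\{1\}$. An element of the kernel of \eqref{jacquet} is killed by averaging over some $J^1(\La_a)\cap N$, so it is zero. An element of the target lifts to a $(J^1(\La)\cap L)$-map $f:\kappa_L\to\pi$. For large $a$, the image of $f$ is fixed by $H^1(\La_a)\cap\bar N$. The average of $f$ over $J^1(\La_a)\cap N$ is then $J^1_P(\La_a)$-equivariant, and it has the same projection to $\pi_N$. This proves surjectivity.

By (T2), an irreducible subquotient $\boxtimes_j\pi_j$ of $\pi_N$ contributes to \eqref{jacquet} only if, for every $j$, the supercuspidal support of $\pi_j$ has endo-class $\Theta_j$. If $\pi\in\cA_n(s)$, this means that $\pi_j$ has inertial support $s_j$, because the $\Theta_j$ are distinct. Such subquotients exist, since $\pi$ is parabolically induced from a representation of this form \cite[\S8]{Ze}. For a finite general linear group, whether a Harish-Chandra restriction of an irreducible representation vanishes depends only on its cuspidal support. So (1) and the first assertion of (2) follow from (T1) and (T2). For $\pi=i_{P_0}^G\sigma$, exactly one term in the geometric lemma contributes to \eqref{jacquet}. It is a parabolic induction of $\sigma$ to $L$, up to an unramified twist, and (T2) gives the last assertion.
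\end{proof}

\begin{definition}
A $k_F$-subspace $W$ of $\sV$ is {\bf admissible} if, for every $j$, one of the following holds:
\begin{enumerate}
\item $\sV_j\subset W$;
\item $k_j=\mathbb{F}_2$, the subspace $W\cap\sV_j$ is a hyperplane of $\sV_j$, and $W$ projects onto $\sV_j$.
\end{enumerate}
\end{definition}

If $q>2$, then $\sV$ is the only admissible subspace. In general the stabiliser $\sP_W$ of an admissible $W$ in $\sG$ is the product of the stabilisers of the $W\cap\sV_j$, because that product acts trivially on $\sV/\bigoplus_j(W\cap\sV_j)$. So $\sP_W$ is a parabolic subgroup. Let $\sM_W$ be its Levi quotient, and let $\cL_W$ be the inverse image of $W$ in $\cM$. We have $\cO_E\cL_W=\cM$ and $J^1\subset K(\cL_W)$. The group $J_W=J\cap K(\cL_W)$ is the inverse image of $\sP_W$ in $J$.

An \emph{admissible datum} $(W,\xi)$ consists of an admissible subspace $W$ and an isomorphism class $\xi$ of irreducible representations of $\sM_W$ with support $\bar s$. We put
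$$\tau(W,\xi)=\ind_{J_W}^{K(\cL_W)}(\kappa\otimes\xi).$$

\begin{theorem}[Main]\label{main}
The representations $\tau(W,\xi)$ are irreducible. The map $(W,\xi)\mapsto(\cL_W,\tau(W,\xi))$ induces a bijection from the $\sG$-orbits of admissible data to the $G$-orbits of typical pairs for $s$.
\end{theorem}

The proof is given in Section \ref{proof}. We first deduce the results of the introduction.

\begin{corollary}
Theorems \ref{thmA} and \ref{thmB} hold.
\end{corollary}

\begin{proof}
Let $W$ be admissible, and let $S$ be the set of $j$ with $\sV_j\not\subset W$. The group $\sM_W$ has a representation with support $\bar s$ if and only if, for each $j\in S$, the $j$-th component of $\bar s$ contains the trivial character of $\GL_1(\mathbb{F}_2)$. By (T2), the indices $j$ with this property correspond bijectively to the elements of $T(s)$. So we may regard $S$ as a subset of $T(s)$.

For given $S$, the orbits of $W$ are classified by the subspace $W/\bigoplus_j(W\cap\sV_j)$ of $\mathbb{F}_2^S$, and there are $c_{\#S}$ of them. By Harish-Chandra theory there are $\prod_{i\in S}p(\mu_i-1)\prod_{i\notin S}p(\mu_i)$ choices for $\xi$. This proves Theorem \ref{thmB}(1).

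Choose a parabolic subgroup $\sP$ of $\sG$ whose Levi quotient carries $\bar\sigma$. Order the factors so that, whenever the trivial character of $\GL_1(\mathbb{F}_2)$ occurs for the index $j$, it occurs on the top quotient of the flag in $\sV_j$. Let $J'$ be the inverse image of $\sP$ in $J$, and put $\lambda'=\kappa\otimes\bar\sigma$. By Proposition \ref{functor}(2) this is a type for $s$. Every admissible datum is conjugate to one for which $\sP\subset\sP_W$ and $\xi|_{\sP}$ contains $\bar\sigma$. Then $J'\subset K(\cL_W)$, and $\tau(W,\xi)$ contains $\lambda'$. Conversely, an irreducible representation of $K_n$ which contains a type for $s$ is typical. This proves Theorem \ref{thmB}(2).

Suppose that $\#T(s)\leq1$. There are then exactly $\prod_ip(\mu_i)$ typical representations, namely the $\tau(\sV,\xi)$. By counting, they all occur in \eqref{induced} for the type in (B2). For any other Bushnell--Kutzko type in $K_n$, the representation \eqref{induced} is again a sum of typical representations. By (B1), the dimensions of its spaces of homomorphisms to irreducible representations of $G$ are unchanged. The unitriangularity in (B2) now shows that \eqref{induced} is independent of the type, up to isomorphism.

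Let $a_\xi$ and $a'_\xi$ be the multiplicities of $\tau(\sV,\xi)$ in \eqref{induced} and in $i_{P_0}^G\sigma$. By Proposition \ref{functor}(2), $a'_\xi$ is the multiplicity of $\xi$ in $\ind_{\sP}^{\sG}\bar\sigma$. Each of the sums
$$\sum_\xi a_\xi^2,\qquad\sum_\xi a_\xi a'_\xi,\qquad\sum_\xi(a'_\xi)^2$$
equals $\prod_i\mu_i!$. This follows for the first from (B2), for the second from (B1) and the geometric lemma, and for the third from Harish-Chandra theory. Hence $\sum_\xi(a_\xi-a'_\xi)^2=0$, which is the multiplicity formula.

Finally suppose that $\#T(s)\geq2$. Let $\pi$ be the irreducible representation induced from the product over $i$ of the generalised Steinberg representations of length $\mu_i$ attached to the $\sigma_i$. By (B1), $\dim\ho_{J_s}(\lambda_s,\pi)=1$. So at most one constituent of \eqref{induced} occurs in $\pi$. On the other hand, there is an admissible datum with $W\neq\sV$. Since $\cF(\pi)$ is pure with support $\bar s$, its Harish-Chandra restriction to $\sM_W$ is non-zero. So $\pi$ contains some $\tau(W,\xi)$, as well as some $\tau(\sV,\xi')$. These give two distinct typical representations of $K_n$, and one of them does not occur in \eqref{induced}.
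\end{proof}

\subsection{An auxiliary graded algebra}
Fix an $E$-sequence $\La$ and an integer $r\geq1$. With the notation of (S2), put $\gamma=\gamma_r$ and $C=C_r$. Write $F[\gamma]=\prod_iF_i$ and $V=\bigoplus_iV_i$ accordingly, and put $D_i=\gr F_i$.

Let $\psi_i$ be a character of $F_i$ whose restriction to $\cO_{F_i}$ is inflated from $\psi_F\circ\tr_{k_{F_i}/k_F}$. The tame corestriction $\co:A\to C$ is defined by
\begin{equation}\label{cores}
\psi_F(\tr(xy))=\prod_i\psi_i\bigl(\tr_{F_i}(\co(x)y\,|\,V_i)\bigr)\qquad(x\in A,\ y\in C).
\end{equation}
It is a homomorphism of $(C,C)$-bimodules. By duality its kernel is $[\gamma,A]$, and $\co(\fa_t)=C\cap\fa_t$ for all $t$. Let $b=(b_i)$ be the class of $\co(\beta-\gamma)$ in $(\gr C)_{-r}$. We consider the commutative graded algebra
$$Z=\prod_iD_i[b_i]\subset\gr A.$$

\begin{lemma}\label{algebra}
We have $Z\subset\gr E$. If $\varepsilon\in E$ is the sum of the idempotents of those $E_j$ for which $d_j=r$, then $\varepsilon Z=\varepsilon\gr E$.
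\end{lemma}

\begin{proof}
We claim that the commutant of $Z$ in $(\gr A)_t$ is the image of
$$\mathfrak{n}_t=\{x\in\fa_t\mid[\beta,x]\in\fa_{t-r+1}\}.$$
Let $x\in\mathfrak{n}_t$. Then $[\gamma,x]\in\fa_{t-r}$, so \eqref{critical} for $\gamma$ gives $x_0\in C\cap\fa_t$ with $x-x_0\in\fa_{t+1}$. Modulo $\fa_{t-r+1}$ we have
$$0\equiv\co([\beta,x])=\co([\beta-\gamma,x])\equiv[\co(\beta-\gamma),x_0].$$
So the class of $x$ commutes with $Z$.

Conversely, an element of $(\gr A)_t$ which commutes with $Z$ lifts to some $x_0\in C\cap\fa_t$, and $\co([\beta,x_0])\in\co(\fa_{t-r+1})$. So there is $y\in A$ with $[\beta,x_0]+[\gamma,y]\in\fa_{t-r+1}$. As $[\beta,x_0]=[\beta-\gamma,x_0]$ lies in $\fa_{t-r}$, so does $[\gamma,y]$. By \eqref{critical} we may take $y\in\fa_{t+1}$. Then $x_0+y\in\mathfrak{n}_t$, and the claim is proved.

Since $B\cap\fa_t\subset\mathfrak{n}_t$, the algebra $Z$ commutes with $\gr B$. Hence $Z\subset\gr E$.

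Assume $\varepsilon\neq0$. All the fields in $\varepsilon E$ have ramification index $e/r$, so $\varepsilon V$ carries an $\varepsilon E$-sequence of period $e/r$. By (S1) it follows that $k_0(\varepsilon\beta,\varepsilon\La)\leq-r$. Thus $[\varepsilon\La,r-1,\varepsilon\beta]$ is semisimple, and \eqref{critical} gives $\varepsilon\mathfrak{n}_t\varepsilon\subset B+\fa_{t+1}$. By the claim, the commutant of $\varepsilon Z$ in $\varepsilon(\gr A)\varepsilon$ is $\varepsilon\gr B$. So its bicommutant is $\varepsilon\gr E$.

It remains to see that $\varepsilon Z$ is its own bicommutant. Over a field, the bicommutant of a matrix consists of the polynomials in that matrix. So the $i$-th component of an element of the bicommutant is a $D_i$-linear endomorphism of $\varepsilon\gr V_i$ which is a polynomial in $b_i$ over the fraction field of $D_i$. The quotient of $\End_{D_i}(\varepsilon\gr V_i)$ by $\varepsilon D_i[b_i]$ is a graded $D_i$-module, so it is torsion-free. Hence this component lies in $\varepsilon D_i[b_i]$.
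\end{proof}

\subsection{Perturbation of semisimple characters}

\begin{definition}
A pair $(\cL,\tau)$ {\bf meets} an $E$-sequence $\La$ if $\ho_{K(\cL)\cap J^1(\La)}(\eta_\La,\tau)\neq0$.
\end{definition}

\begin{proposition}\label{stable}
Suppose that $(\cL,\tau)$ is typical for $s$ and meets $\La$. Then $\gr\cL$ is stable under $(\gr E)_r$ for every $r\geq1$.
\end{proposition}

\begin{proof}
Fix $r$, and keep the notation of the previous subsection. We first show that $\gr\cL$ is stable under $Z_r$, the part of $Z$ of degree $r$. Let $v\in(\gr\cL)_t$, and let $w$ be a $k_F$-linear form on $(\gr V)_{t+r}$ which vanishes on $(\gr\cL)_{t+r}$. We must show that $w(Z_rv)=0$.

By duality there is $c\in\fa_{-r}$ such that
$$\tr(cx)\bmod\fP_F=w(\bar xv)\qquad(x\in\fa_r),$$
where $\bar x$ is the class of $x$ in $(\gr A)_r$. If $x\cL\subset\cL$, then $\bar xv\in\gr\cL$. So $\psi_c$ is trivial on $K(\cL)\cap U^r(\La)$, and the characters $\theta_\La$ and $\theta_\La\psi_c$ of $H^r$ agree on $K(\cL)\cap H^r$. By Lemma \ref{occurs}, some $\pi\in\cA_n(s)$ contains $\theta_\La\psi_c$. By Lemma \ref{occurs} and Proposition \ref{functor}(1), every member of $\cA_n(s)$ contains $\theta_\La$. Hence the characters $\theta_r\psi_{\beta-\gamma}$ and $\theta_r\psi_{\beta-\gamma+c}$ of $H^r$ are intertwined by some $g\in G$.

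We pass to derived strata as in \cite[\S9]{SkS}. Both characters equal $\theta_r$ on $H^{r+1}$, so $g\in\Gamma y\Gamma$ with $y\in C^\times$, by (S4). Conjugation by $\Gamma$ does not change the restriction of either character to $C\cap U^r(\La)$. Thus $y$ intertwines these restrictions. As $y$ also intertwines $\theta_r$, it intertwines $\psi_{\beta-\gamma}$ with $\psi_{\beta-\gamma+c}$ on $C\cap U^r(\La)$. By duality, the cosets
$$\co(\beta-\gamma)+C\cap\fa_{1-r}\qquad\text{and}\qquad\co(\beta-\gamma+c)+C\cap\fa_{1-r}$$
contain elements which are conjugate under $C^\times$. These elements have the same characteristic polynomial over each $F_i$. Let $(\delta_i)$ be the class of $\co(c)$ in $(\gr C)_{-r}$. Passing to graded objects, we find that $b_i$ and $b_i+\delta_i$ have the same characteristic polynomial on the free $D_i$-module $\gr V_i$.

We compute $\delta_i$. Write $v=\sum_iv_i$ with $v_i\in\gr V_i$. Let $w_i:\gr V_i\to D_i$ be the $D_i$-linear map of degree $-t-r$ such that $\tr_{k_{F_i}/k_F}\circ w_i=w$ on $(\gr V_i)_{t+r}$. For $x=(x_i)\in(\gr C)_r$ we have $w(xv)=\sum_i\tr_{k_{F_i}/k_F}w_i(x_iv_i)$. Comparison with \eqref{cores} shows that $\delta_i$ is the map $u\mapsto w_i(u)v_i$. It has rank at most one, so
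$$\det(X-b_i-\delta_i)=\det(X-b_i)\Bigl(1-\sum_{a\geq0}w_i(b_i^av_i)X^{-a-1}\Bigr).$$
Therefore $w_i(b_i^av_i)=0$ for all $i$ and all $a\geq0$. Since the $w_i$ are $D_i$-linear, we obtain $w(Z_rv)=0$.

We now prove the proposition by induction on $r$. The space $(\gr E)_r$ is the sum of the $(\gr E_j)_r$ with $d_j\mid r$. If $d_j<r$, then $(\gr E_j)_r=(\gr E_j)_{d_j}(\gr E_j)_{r-d_j}$ preserves $\gr\cL$ by the inductive hypothesis. So $(1-\varepsilon)(\gr E)_r$ preserves $\gr\cL$. By Lemma \ref{algebra} we have $(\gr E)_r=Z_r+(1-\varepsilon)(\gr E)_r$, and the result follows.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\subsection*{The representations attached to admissible data}
Let $(W,\xi)$ and $(W',\xi')$ be admissible data. Suppose that $g\in G$ carries $\cL_W$ to $\cL_{W'}$ and intertwines $\kappa\otimes\xi$ with $\kappa\otimes\xi'$. By (S3), $g\in J^1yJ^1$ for some $y\in B^\times$. As $J^1$ stabilises both lattices, $y\cL_W=\cL_{W'}$. Taking $\cO_E$-spans gives $y\cM=\cM$, so $g\in J$. Since $\kappa$ is irreducible on $J^1$, the image of $g$ in $\sG$ carries $(W,\xi)$ to $(W',\xi')$.

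In particular, the intertwining of $\kappa\otimes\xi$ in $K(\cL_W)$ is $J_W$. By Mackey's formula, $\tau(W,\xi)$ is irreducible, and two data give conjugate pairs if and only if they are conjugate under $\sG$.

Suppose that an irreducible representation $\pi$ of $G$ contains $\tau(W,\xi)$. Then $\cF(\pi)|_{\sP_W}$ contains $\xi$, so $\cF(\pi)$ has a constituent with support $\bar s$. By Proposition \ref{functor}(2), $\pi\in\cA_n(s)$. Hence $\tau(W,\xi)$ is typical.

It remains to show that every typical pair is conjugate to one of these.

\subsection*{Passing to a neighbour}
Let $(\cL,\tau)$ be typical for $s$, put $K=K(\cL)$, and suppose that the pair meets $\La$. Let $\sH$ be the image of $K\cap J(\La)$ in $\sG_\La$. It acts on the non-zero space
\begin{equation}\label{X}
X=\ho_{K\cap J^1(\La)}(\kappa_\La,\tau)
\end{equation}
by $x\cdot f=\tau(x)f\kappa_\La(x)^{-1}$.

\begin{lemma}\label{step}\leavevmode
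\begin{enumerate}
\item The representation $\ind_{\sH}^{\sG_\La}X$ is pure. If $\La=\La_{\cM}$, its support is $\bar s$.
\item Let $Y$ be an $\sH$-stable graded $\gr E$-submodule of $\gr V$, and let $\La'$ be the neighbour defined by $Y$. There is $u\in Q=Q(\La,\La')$ such that $(u\cL,{}^u\tau)$ meets $\La'$.
\item If in addition $\La(1)\subset\cL\subset\La'(0)$, then $(\cL,\tau)$ itself meets $\La'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\rho$ is an irreducible constituent of $\ind_{\sH}^{\sG_\La}X$, then
$$\ho_{K\cap J(\La)}(\kappa_\La\otimes\rho,\tau)=\ho_{\sH}(\rho,X)\neq0.$$
By Lemma \ref{occurs}, $\rho$ occurs in $\cF_\La(\pi)$ for some $\pi\in\cA_n(s)$. So (1) follows from Proposition \ref{functor}.

For (2), apply Lemma \ref{gauss} to the stabiliser of $Y$. Its unipotent radical lies in $\sH$ and acts trivially on $X$. Hence
$$\ho_{K\cap Q\cap J(\La)}(\kappa_\La,\tau)\neq0.$$
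Let $\nu$ be the representation of $Q$ in Lemma \ref{neighbour}. Its first description gives $\ho_{K\cap Q}(\nu,\tau)\neq0$. Its second description and Mackey's formula then give $u\in Q$ with
$$\ho_{uKu^{-1}\cap Q\cap J(\La')}(\kappa_{\La'},{}^u\tau)\neq0.$$
As $J^1(\La')\subset Q$, this proves (2).

The group $Q$ acts trivially on $\La'(0)/\La(1)$. Under the hypothesis of (3) it therefore stabilises $\cL$, and $(u\cL,{}^u\tau)=(\cL,\tau)$.
\end{proof}

\subsection*{The descent}

\begin{proposition}\label{descent}
Every typical pair for $s$ is conjugate to a pair $(\cL,\tau)$ which meets $\La_{\cM}$ and satisfies $\La_{\cM}(1)\subset\cL$ and $\cO_E\cL=\cM$.
\end{proposition}

\begin{proof}
Let $(\cL,\tau)$ be typical. Then $\tau$ occurs in some $\pi\in\cA_n(s)$. By Proposition \ref{functor}(2), $\pi$ is a quotient of $\text{c-}\ind_{J^1}^G\kappa$. By Mackey's formula, a conjugate of $(\cL,\tau)$ meets $\La_{\cM}$. So we may assume that $(\cL,\tau)$ meets some $E$-sequence $\La$.

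Let $\alpha$ be the largest integer with $\cL\subset\La(\alpha)$, and let $\omega$ be the smallest integer with $\La(\omega+1)\subset\cL$. Put
$$Y=(\gr E)\,(\gr\cL)_\alpha.$$
This module is $\sH$-stable, since $\sH$ preserves $\gr\cL$ and commutes with $\gr E$. The neighbour $\La'$ which it defines satisfies $\cL\subset\La'(\alpha)$.

Suppose that $\omega>\alpha$. By Proposition \ref{stable},
$$Y_\omega=(\gr E)_{\omega-\alpha}(\gr\cL)_\alpha\subset(\gr\cL)_\omega.$$
As $\La(\omega+1)\subset\cL$, this gives $\La'(\omega)\subset\cL$. The element $u$ of Lemma \ref{step}(2) stabilises the lattices of $\La'$, so
$$\La'(\omega)\subset u\cL\subset\La'(\alpha).$$
Replacing $(\cL,\tau)$ and $\La$ by $(u\cL,{}^u\tau)$ and $\La'$ therefore decreases $\omega-\alpha$. After finitely many steps we have $\omega\leq\alpha$.

Translate $\La$ so that $\alpha=0$. Then $\La(1)\subset\cL\subset\La(0)$. Form $Y$ and $\La'$ once more. We have $\La'(0)=\cO_E\cL$, and $(\cL,\tau)$ meets $\La'$ by Lemma \ref{step}(3). So we may assume that $(\cL,\tau)$ meets a sequence $\La$ with
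\begin{equation}\label{position}
\La(1)\subset\cL,\qquad\La(0)=\cO_E\cL.
\end{equation}

Finally, consider the neighbour given by
$$\La'^j(t)=\begin{cases}\La^j(t)&\text{if }d_j\mid t,\\ \La^j(t+1)&\text{otherwise.}\end{cases}$$
The corresponding submodule of $\gr V$ is stable under all of $\sG_\La$, and $\La'(0)=\La(0)$. By Lemma \ref{step}(3), the pair meets $\La'$, and $\La'$ again satisfies \eqref{position}. After $e$ repetitions we reach the sequence $\La_{\cO_E\cL}$. It remains to conjugate by an element of $B^\times$ which carries $\cO_E\cL$ to $\cM$.
\end{proof}

\subsection*{End of the proof}
Let $(\cL,\tau)$ be as in Proposition \ref{descent}, and let $W$ be the image of $\cL$ in $\sV$. It generates $\sV$ as a module over $\prod_jk_j$. We have $J^1\subset K(\cL)$. Take $\La=\La_{\cM}$ in \eqref{X}. Then $\sH$ is the stabiliser of $W$ in $\sG$, we have $X=\ho_{J^1}(\kappa,\tau)$, and $\ind_{\sH}^{\sG}X$ is pure with support $\bar s$. We show that $W$ is admissible. Fix $j$, and put $W_j=W\cap\sV_j$.

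\emph{The case $k_j\neq\mathbb{F}_2$.} The support of an irreducible representation determines its central character. So the centre of $\sG$ acts by scalars on $\ind_{\sH}^{\sG}X$, which forces it to lie in $\sH$. Regard $k_j$ as an ideal of $\prod_jk_j$. The additive group $\{x\in k_j\mid xW\subset W\}$ then contains $a-1$ for every $a\in k_j^\times$. It thus contains more than half of $k_j$, so it equals $k_j$. Hence $\sV_j=k_jW\subset W$.

\emph{The case $k_j=\mathbb{F}_2$.} Here $W$ projects onto $\sV_j$, and so
$$\sH_j:=\sH\cap\GL(\sV_j)=\{g\in\GL(\sV_j)\mid(g-1)\sV_j\subset W_j\}.$$
The representation $\ind_{\sH_j}^{\GL(\sV_j)}X$ is contained in the restriction of $\ind_{\sH}^{\sG}X$, so it is pure. Let $\sP_j$ be the stabiliser of $W_j$ in $\GL(\sV_j)$. By Lemma \ref{gauss}, its unipotent radical acts trivially on $X$. So $\sH_j$ acts on $X$ through $\GL(W_j)$, and $\ind_{\sH_j}^{\sP_j}X$ is the inflation of
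$$X\boxtimes\mathbb{C}[\GL(\sV_j/W_j)].$$
By purity, all irreducible representations of $\GL(\sV_j/W_j)$ have the same cuspidal support. If $\dim\sV_j/W_j\geq2$, the trivial representation and a cuspidal representation have different supports. Hence $\dim\sV_j/W_j\leq1$.

Thus $W$ is admissible, $\cL=\cL_W$ and $\sH=\sP_W$. By Lemma \ref{gauss}, the action of $\sP_W$ on $X$ factors through $\sM_W$. Let $\xi$ be an irreducible constituent of $X$. Its support is that of the constituents of $\ind_{\sP_W}^{\sG}\xi$, namely $\bar s$. So $(W,\xi)$ is an admissible datum, and $\tau|_{J_W}$ contains $\kappa\otimes\xi$. As $\tau(W,\xi)$ is irreducible, Frobenius reciprocity gives $\tau\simeq\tau(W,\xi)$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
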